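# Scattering symplectic structures beyond the Weinstein range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an existence h-principle for scattering symplectic forms on a closed $2n$-manifold with prescribed singular hypersurface, provided the complement has handles of index at most $2n-6-\log_2 n$. Earlier methods stop at index $n$. The proof combines a new existence theorem for Liouville domains with a gluing theorem that needs no matching of contact structures. We also determine which closed manifolds, orientable or not, are scattering symplectic, and we compute Poisson cohomology for poles of every order.

## 1. Introduction

Let $M$ be a closed connected $2n$-manifold and $Z\subset M$ a nonempty closed hypersurface, possibly disconnected or one-sided. The bundle ${}^{sc}T^*M$ equals $T^*M$ away from $Z$, and is generated near $Z=\{x=0\}$ by $dx/x^2$ and the $dy_i/x$. A *formal scattering symplectic form* is a nondegenerate section of $\Lambda^2\,{}^{sc}T^*M$. It is *scattering symplectic* if it is closed. Homotopies of 2-forms are always through nondegenerate forms.

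Let $W$ be the complement of an open tubular neighbourhood of $Z$. Its boundary is a double cover $p:Y\to Z$, with deck involution $\tau$.

### Previously known results

Lanius [Lan] introduced these structures. She constructed one on $S^{2n}$ with singular locus the equator, glued two strong fillings of the same contact manifold, and computed the Poisson cohomology. Alboresi [Al] showed that scattering symplectic manifolds are exactly the gluings of weak fillings with matching boundaries. Klaasse [Kl] gave bundle-theoretic obstructions.

Two further results follow by combining published theorems with Lanius's gluing, and I regard them as known.

* Let $n\ge3$, let $Z$ be two-sided, and let $W$ have handles of index at most $n$. If a formal form exists, then a genuine one does. This follows from Eliashberg's existence theorem [CE] and Lazarev's theorem on matching contact boundaries [Laz].
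* Every orientable stably complex $M$ is scattering symplectic for some $Z$. This follows from Breen [Br], who uses convex hypersurface theory, and from Baykur [Ba] in dimension four.

The bound $n$ is the limit of Weinstein handle theory. Beyond it there are special families of Liouville domains [Mc, MNW, Av], and an h-principle for cobordisms with a nonempty overtwisted concave end [EMu]. I know of no earlier general existence theorem for Liouville domains past index $n$.

### New results

Put
$$\kappa(n)=\max\{n,\ \lfloor 2n-6-\log_2n\rfloor\}.$$

**Theorem A.** *Let $n\ge3$, and suppose $W$ has a handle decomposition with indices at most $\kappa(n)$. Then every formal scattering symplectic form on $(M,Z)$ is homotopic to a scattering symplectic form $\omega$. The class $[\omega|_W]$ can be taken to be the restriction of any given class in $H^2(M;\mathbb R)$.*

By Wall [Wa], the hypothesis holds if $(W,Y)$ is $c(n)$-connected, where $c(n)=\min\{n-1,\lceil\log_2n\rceil+5\}$. So the connectivity required drops from linear to logarithmic. The two ingredients are as follows.

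**Theorem B.** *Let $n\geq3$, and let $X$ be a compact $2n$-manifold built from handles of index at most $\kappa(n)$. Every nondegenerate 2-form on $X$ is homotopic to $d\lambda$ for a Liouville domain structure $\lambda$ on $X$.*

**Theorem C.** *Let $n\ge3$, and let $\eta$ be a formal scattering symplectic form on any pair $(M,Z)$. Let $\omega_W$ be a symplectic form on $W$ such that*

1. *$\omega_W$ is homotopic to $\eta|_W$;*
2. *$\omega_W$ weakly fills some contact structure on $Y$;*
3. *$[\omega_W]$ extends to a class in $H^2(M;\mathbb R)$.*

*Then $\omega_W$ extends to a scattering symplectic form homotopic to $\eta$. Conversely, if $\eta$ is homotopic to a scattering symplectic form, then such an $\omega_W$ exists.*

The contact structure in (2) need not be $\tau$-invariant. Compared with what follows from [Laz], Theorem C adds one-sided hypersurfaces, weak fillings, and control of the homotopy class.

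When $Z$ is not prescribed, the existence problem has a complete answer. The new part is sufficiency for non-orientable $M$.

**Theorem D.** *Let $n\ge2$. The manifold $M$ is scattering symplectic for some $Z$ if and only if $TM\oplus\det TM$ is stably complex.*

Finally, Theorem E in §6 extends Lanius's cohomology computation from poles of order two to poles of every order, and corrects one summand in her formula.

I do not know whether Theorem A holds with no bound on the indices. Theorem C reduces that question exactly to the existence of weak fillings.

## 2. Conventions and quoted results

Contact structures are cooriented, "overtwisted" means overtwisted on every component, and corners are rounded. A symplectic form $\omega$ *weakly fills* the positive contact structure $\ker\alpha$ on the boundary if $\alpha\wedge(\omega+t\,d\alpha)^{n-1}>0$ there for all $t\ge0$.

An *almost contact structure* on $Y$ is a pair $(a,b)$ of a 1-form and a 2-form with $a\wedge b^{n-1}\neq0$. A contact structure determines such a pair $(\alpha,d\alpha)$ up to contractible choice. A nondegenerate form $dt\wedge a_t+b_t$ on $Y\times I$ is the same as a path of almost contact structures, which we call *its path*.

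Write a neighbourhood of $Z$ as $(Y\times[-1,1])/((y,x)\sim(\tau y,-x))$. There a formal scattering symplectic form is
$$\eta=-2x^{-3}dx\wedge a_x+x^{-2}b_x,\qquad \tau^*(a_{-x},b_{-x})=(a_x,b_x),\tag{1}$$
with each $(a_x,b_x)$ almost contact. So, up to homotopy, $\eta$ consists of a nondegenerate form on $W$ and a path from its boundary structure to a $\tau$-invariant structure. Appending a path of invariant structures does not change the homotopy class.

We use the following results.

**(F1) Weinstein structures** [CE, Theorem 13.1]. Consider a $2n$-dimensional cobordism with handles of index at most $n$, and a nondegenerate form which is Liouville near the negative boundary. Suppose $n\ge3$, or $n=2$ and the negative boundary is overtwisted. Then the form is homotopic, relative to that boundary, to a Weinstein form with the same handles. The conclusion also holds for four-dimensional 1-handlebodies.

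**(F2) Overtwisted structures** [BEM]. In dimension at least three, every almost contact structure is homotopic to an overtwisted contact structure, relative to the boundary if it is already contact there. Homotopic overtwisted structures on a closed manifold are isotopic. With an overtwisted disc fixed, contact structures include into almost contact structures by a weak homotopy equivalence.

It follows that *every path of almost contact structures with overtwisted endpoints is homotopic, relative to its endpoints, to a path of contact structures*. Indeed, the isotopy statement reduces this to loops. A loop can be made constant near an overtwisted disc because $SO(2n-1)/U(n-1)$ is simply connected.

**(F3) Overtwisted ends** [CMP]. For $n\ge3$, every closed contact manifold $Y^{2n-1}$ is the positive end of a Weinstein structure on $Y\times I$ with overtwisted negative end. Contact $(+1)$-surgery on a loose Legendrian sphere is overtwisted. For $n=2$ the latter holds for stabilized knots [OS, Chapter 11].

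**(F4) Contact embeddings** ([Gr], [EMi, §12.3]; see also [CPP]). A *formal contact embedding* is an embedding $f$ together with a homotopy of monomorphisms $\Phi_s$ over $f$, from $df$ to a monomorphism respecting the contact hyperplanes and their conformal symplectic structures. Suppose the source is open and has codimension two. Then, near any compact subset, every formal contact embedding is homotopic through formal contact embeddings to a genuine one.

**(F5) Liouville pairs** [MNW, Theorem C and its proof]. For every odd $d$ there is a closed connected $d$-manifold $N_d$ such that $N_d\times I$ is a Liouville domain with symplectically trivial tangent bundle. Here $N_1=S^1$. In general $N_d$ is a compact quotient of a solvable Lie group, and the Liouville form is $e^s\alpha_++e^{-s}\alpha_-$ with $\alpha_\pm$ left-invariant. The triviality holds because, in an invariant frame, the coefficients of the symplectic form depend only on $s$.

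## 3. Liouville handles of high index

Call a nondegenerate form on a compact manifold *realizable* if it is homotopic to the symplectic form of a Liouville domain structure.

The idea is to cut the core of a $k$-handle along a closed hypersurface $N$. The two remaining pieces need only handles of lower index. For a suitable $N$, the piece between them is a Liouville handle that can be attached flexibly.

Let $N$ be a stably framed closed connected $j$-manifold, and let $j+q=2l$ with $q\ge2$. The map $SO(2l)/U(l)\to SO/U$ is $(2l-1)$-connected. So, for each orientation of $N\times D^q$, exactly one homotopy class of nondegenerate forms is stably constant in the framing. We call these forms *induced* by the framing. Changing the framing by a constant matrix does not change this notion.

**Lemma 1.** *Let $r\ge1$, $j\equiv r\pmod 2$ and $r\le j\le\lceil2^r/3\rceil$. There are a closed connected hypersurface $N\subset\mathbb R^{j+1}$ and a Liouville domain structure on $F=N\times D^r$ with the following property. The product symplectic form on $F\times D^4$ is induced by the stable framing that $N$ inherits from $\mathbb R^{j+1}$.*

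*Proof.* We first write $j=d_1+\dots+d_r$ with all $d_i$ odd, $d_1=1$, and
$$d_{i+1}\le d_1+\dots+d_i.$$
This is possible by induction on $r$. Put $m_r=\lceil2^r/3\rceil$. Then $m_r\equiv r\pmod2$, and $m_{r+1}-m_r$ is the largest odd integer not exceeding $m_r$. If $j$ is admissible for $r+1$, use $j=(j-1)+1$ when $j\le m_r+1$, and $j=m_r+(j-m_r)$ otherwise.

Let $N=\prod N_{d_i}$ and $F=\prod(N_{d_i}\times I)$. Give each $N_{d_i}$ the stable framing coming from a symplectic trivialization in (F5). For the first factor $S^1$, use the framing of an annulus in the plane. The form on $F\times D^4$ is induced by the product framing.

It remains to embed $N$ as a hypersurface with this framing. Suppose a partial product $A$ of dimension $a$ has an embedding $A\times\mathbb R\subset\mathbb R^{a+1}$ inducing its framing. This holds for the first factor. Let the next factor be $N_d$, so $d\le a$.

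By the Smale–Hirsch theorem, the framing of $N_d$ is induced by an immersion of $N_d$ in $\mathbb R^{d+a+1}$ with framed normal bundle. Since $d+a+1>2d$, a small perturbation makes it an embedding. The composite
$$N_d\times A\times\mathbb R\subset N_d\times\mathbb R^{a+1}\subset\mathbb R^{d+a+1}$$
induces the product stable framing, up to a constant matrix. ∎

For a Liouville domain $(F,\lambda_F)$ of dimension $2n-4$, set
$$H=F\times D^2\times[-1,1]_z\times[-1,1]_q,\qquad \lambda_H=\lambda_F+\lambda_{\mathbb C}+q\,dz+2z\,dq,$$
where $\lambda_{\mathbb C}$ is the radial Liouville form on $D^2$. Let $\partial_-H=\{q=\pm1\}$. This is Avdek's handle [Av] for the Liouville hypersurface $F\times D^2$.

**Lemma 2.** *Let $X_1=X_0\cup_fH$ for an embedding $f:\partial_-H\to\partial X_0$. Let $\eta$ be a nondegenerate form on $X_1$. If $\eta|_{X_0}$ is realizable and $\eta|_H$ is homotopic to $d\lambda_H$, then $\eta$ is realizable.*

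*Proof.* Insert a collar $\partial_-H\times I$ between $X_0$ and $H$. Deform $\eta$ so that it is Liouville on $X_0$, with contact boundary $\xi$, and equals $d\lambda_H$ on $H$. The collar records a path from $f^*\xi$ to $\ker(\lambda_F+\lambda_{\mathbb C}\pm dz)$. Lifting this path to bundle automorphisms makes $f$ a formal contact embedding $(f,\Phi_s)$ of codimension zero. Homotopic formal embeddings give the same pair $(X_1,\eta)$ up to diffeomorphism and homotopy. Shrinking $D^2$ to a smaller disc $D^2_\delta$ does not change the pair either.

Write $\partial_-H=V\times D^2$. The contact submanifold $V\times\{0\}$ has codimension two, and each of its components has nonempty boundary. Apply (F4) to a slight open enlargement of it. By isotopy extension and homotopy lifting, the resulting homotopy extends to formal contact embeddings of $V\times D^2$. We may therefore assume that $f|_V$ is a contact embedding and that $\Phi_s|_{TV}=df|_{TV}$.

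Along $V$, the maps $\Phi_s$ are now a path of normal framings, ending at a framing of the conformal symplectic normal bundle. The contact neighbourhood theorem realizes the last framing by a contact embedding of $V\times D^2_\delta$. Uniqueness of tubular neighbourhoods realizes the path by an isotopy from $f$ to this embedding. So, after shrinking $D^2$, we may assume that $(f,\Phi_s)$ is a genuine contact embedding.

Move $\partial X_0$ along the Liouville flow in the completion of $X_0$ so that $f$ preserves contact forms. The Liouville field of $\lambda_H$ is the sum of the Liouville fields of $F$ and $D^2_\delta$ and the field $2z\partial_z-q\partial_q$. It points into $H$ along $\partial_-H$ and out of every other face. Gluing along flow lines therefore gives a Liouville form on $X_1$ whose field is outward transverse to every boundary face. Rounding the corners finishes the proof. ∎

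**Proof of Theorem B.** We show by induction on $k\le\kappa(n)$ that if $X_1$ is obtained from $X_0$ by attaching a $k$-handle, and $\eta$ is a nondegenerate form on $X_1$ with $\eta|_{X_0}$ realizable, then $\eta$ is realizable. For $k\le n$ this is (F1).

Let $n<k\le\kappa(n)$, and put $j=k-1$ and $r=2n-3-k$. Then $j\equiv r\pmod 2$ and $r\le j$. Also $r\ge3+\log_2n$, so $2^r/3>2n>j$. Take $N$ and $F$ from Lemma 1, noting that $\dim F=2n-4$.

Place $N$ in the interior of the core $D^k$ of the handle. By the Jordan–Brouwer theorem,
$$D^k=B_{\rm out}\cup(N\times[-1,1])\cup B_{\rm in}.$$
Here $B_{\rm out}$ is a connected cobordism from $S^{k-1}$ to $N$, and $B_{\rm in}$ is a connected cobordism from the empty set to $N$. Both have nonempty outgoing boundary, so both can be built without $k$-handles. Hence
$$X'=\big(X_0\cup(B_{\rm out}\times D^{2n-k})\big)\sqcup\big(B_{\rm in}\times D^{2n-k}\big)$$
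is obtained from $X_0$ by handles of index less than $k$. By induction, $\eta|_{X'}$ is realizable.

Since $2n-k=r+3$, we can write $D^{2n-k}=D^r\times D^2\times[-1,1]_z$. The remaining piece $N\times[-1,1]_q\times D^{2n-k}$ is then $H$, attached to $X'$ along $\partial_-H$. Choose the identification so that $\eta$ and $d\lambda_H$ give the same orientation.

The whole $k$-handle is contractible, so $\eta$ is homotopic on it to a constant form. Thus $\eta|_H$ is induced by the Euclidean framing of $N$. By Lemma 1, so is $d\lambda_H$. The two forms are homotopic, and Lemma 2 completes the induction. ∎

The proof only needs $r\geq1$ and $k-1\le\lceil2^r/3\rceil$. For example, it shows that $S^{10}\times D^8$ is a Liouville domain.

## 4. Gluing

If $\tau$ acts freely on some boundary components of a manifold $X$, let $X_\tau$ be the manifold obtained by identifying $y$ with $\tau y$ there. Thus $M\cong W_\tau$.

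The next lemma is an equivariant form of the stacking construction of Lazarev [Laz]; see also Conway–Etnyre [CoE].

**Lemma 3.** *Let $\tau$ be a free involution of a closed contact manifold $(Y^{2n-1},\xi_0)$, preserving $\xi_0$ and its coorientation. Let $C$ be a Weinstein cobordism from $(Y,\xi_0)$ to $(Y_1,\xi_1)$.*

*After changing the identification $\partial_-C=Y$ by a contact isotopy, there is a Liouville cobordism $C'$ from $(Y_1,\xi_1)$ to some $(Y_2,\xi_2)$ with the following properties.*

* *(a) $C\cup C'$ deforms, with fixed ends, to a Liouville cobordism $G$ on which $\tau$ extends to a free involution preserving the Liouville form.*
* *(b) $C'_\tau$ and $C_\tau$ are diffeomorphic relative to $Y_1$.*
* *(c) If $n\ge3$ and $C$ is smoothly a product, then $G$ is equivariantly a product.*

*Proof.* Let $A\subset Y$ be the set of points whose Liouville trajectory never reaches $Y_1$. It is compact. Stable manifolds are isotropic, so $A$ is a finite union of submanifolds of dimension at most $n-1$.

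We can arrange that $A\cap\tau A=\varnothing$. Contact vector fields take arbitrary independent values at the distinct points $y$ and $\tau y$. By compactness, there is a finite-dimensional family $g_v$ of contactomorphisms near the identity such that
$$(v,y,y')\mapsto(g_vy,\ \tau g_vy')$$
is transverse to the diagonal using the $v$-directions alone. Since $2(n-1)<2n-1$, Sard's theorem gives $g_vA\cap\tau g_vA=\varnothing$ for almost every $v$.

Choose a compact codimension-zero neighbourhood $V$ of $A$ with $V\cap\tau V=\varnothing$. Enlarge $C$ in its completion so that two conditions hold: the contact form $\alpha_0$ on $Y$ is invariant, and all trajectories starting near $Y\setminus\operatorname{int}V$ reach $Y_1$ at the same time $T$.

Then $C$ is $([0,T]\times Y,e^t\alpha_0)$ with $[0,T]\times V$ replaced by a block $C_V$. The block has bottom $V$, side $[0,T]\times\partial V$, and a top which we call $V'$. It is built on $V$ from handles of index at most $n$.

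(a) For $0\le u\le T$, form $G_u$ from $([0,2T]\times Y,e^t\alpha_0)$ as follows. Over $V$, insert $C_V$ at heights $[0,T]$. Over $\tau V$, insert a copy of $C_V$ at heights $[u,u+T]$, with its form multiplied by $e^u$. Above each block, continue with the symplectization of its top. This is a smooth family of Liouville cobordisms with fixed ends. The member $G=G_0$ is equivariant, and the lower half of $G_T$ is $C$. Let $C'$ be the upper half of $G_T$.

(b) Let $p:Y\to Y/\tau$ be the projection. Over the complement of $p(V)$, both $C_\tau$ and $C'_\tau$ are the interval bundle associated with $p$. Over $p(V)$, both are a copy of $C_V$ running from $\tau V\subset Y_1$ to $V'\subset Y_1$, with one collar added. In $C_\tau$ the collar is at the bottom of the block, and in $C'_\tau$ it is at the top. Sliding the block along the interval gives the diffeomorphism.

(c) The inclusion $Y\to Y\cup_VC_V$ is a simple homotopy equivalence, because $C$ is a product and collapses onto the target. Its pushout along $p$ is therefore a simple homotopy equivalence
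$$Y/\tau\to(Y/\tau)\cup_VC_V.$$
The cobordism $G/\tau$ collapses onto this last space. From its other end, $G/\tau$ is built from handles of index at least $n\ge3$, so that end includes by an isomorphism on fundamental groups. By duality, $G/\tau$ is an s-cobordism. Its dimension is at least six, so it is a product. ∎

**Proof of Theorem C.** Let $\omega_W$ weakly fill $\xi_1=\ker\alpha_1$, and put $\omega_Y=\omega_W|_{TY}$. The form $\omega_Y+d(s\alpha_1)$ is symplectic on $Y\times[0,\infty)$, and extends $\omega_W$ for a suitable collar [MNW]. After rescaling, its path joins the boundary structure of $\omega_W$ to $\xi_1$.

We can therefore represent the class of $\eta$ by $\omega_W$, this path, and a further path $\gamma$ from $\xi_1$ to an invariant structure $\xi_0$. By (F2) on $Z$, we may take $\xi_0$ to be an invariant overtwisted contact structure.

*Step 1: reaching an invariant contact structure.* By (F3), there is a Weinstein structure on $Y\times I$ from an overtwisted structure $\xi'$ to $\xi_1$. Call its path $\delta$. By (F2), the path $\gamma^{-1}\delta^{-1}$ from $\xi_0$ to $\xi'$ is homotopic to a path of contact structures $\ker\mu_t$. For large $K$, the Liouville form $e^{Kt}\mu_t$ realizes this path without critical points. Concatenating gives a Weinstein structure on $C=Y\times[0,1]$ from $\xi_0$ to $\xi_1$ whose path is homotopic to $\gamma^{-1}$.

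Apply Lemma 3. The contact isotopy used there preserves $\xi_0$, so it does not change the class of this path. By (a) and (c), we can identify $C\cup C'$ with $Y\times[0,2]$ so that the contact form $\alpha_2$ at the top is invariant and the total path is homotopic to a path $\rho$ of invariant structures.

The product $C$ is a collar of the negative boundary. By uniqueness of collars, we may isotope the identification, fixing the boundary, so that it is the given one on $C$. Then $C'=Y\times[1,2]$ has path homotopic to $\gamma\rho$.

*Step 2: extending the form.* Let $\lambda$ be the Liouville form of $C'$, completed at the positive end. Take the product structure to follow the Liouville flow near both ends, and choose $\alpha_1=\lambda|_{\partial_-C'}$. By hypothesis (3), $\omega_Y=p^*\beta+d\theta$ for a closed form $\beta$ on $Z$.

Let $\chi$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Attach to $W$ the cylinder $Y\times[0,3R]$ with the form
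$$p^*\beta+d\big(\chi(s/R)\theta\big)+d(s\alpha_1),$$
followed by the completed $C'$ with the form $p^*\beta+3R\,d\lambda$.

For $s\le R$ this is symplectic by the weak filling condition. On the rest, substitute $s=Ru$ and divide by $R$. The result is an $O(1/R)$ perturbation of a fixed exact symplectic form, uniformly on the conical end. So it is symplectic for large $R$, and the perturbation does not change the homotopy class.

Near infinity the form is $p^*\beta+d(s\alpha_2)$. Set $s=x^{-2}$. Then
$$p^*\beta+d(\alpha_2/x^2)$$
is invariant under $(y,x)\mapsto(\tau y,-x)$ and is nondegenerate as a scattering form at $x=0$. We obtain a scattering symplectic form on $(M,Z)$ extending $\omega_W$. It is represented by $\gamma\rho$ with $\rho$ invariant, so it is homotopic to $\eta$.

*Converse* (compare [Al]). Write a scattering symplectic form $\omega$ as in (1). Closedness gives $b_0=da_0$, so $a_0$ is a contact form. Since $b_\varepsilon+t\,da_0=(1+t)\,da_0+O(\varepsilon)$, the complement of $\{|x|<\varepsilon\}$ weakly fills $\ker a_0$ for small $\varepsilon$.

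The class $x^{-2}[b_x]\in H^2(Y;\mathbb R)$ is constant for $x>0$. It therefore equals $\frac12[\partial_x^2b_x]_{x=0}$, which is $\tau$-invariant by (1). So it comes from $Z$, and the Mayer–Vietoris sequence gives (3). ∎

**Proof of Theorem A.** Theorem B gives a Liouville form $\lambda$ on $W$ with $d\lambda$ homotopic to $\eta|_W$. Let $\sigma$ be a closed form on $M$ in the given class. For large $R$, the form $R\,d\lambda+\sigma|_W$ satisfies the hypotheses of Theorem C. ∎

This strengthens Lanius's theorem on spheres.

**Corollary.** *Let $n\ge3$. Every $c(n)$-connected closed hypersurface of $S^{2n}$ that bounds a domain of Euler characteristic $1$ is the singular locus of a scattering symplectic form.*

*Proof.* By van Kampen and Mayer–Vietoris, the two sides $W_\pm$ are $c(n)$-connected. Hence so are the pairs $(W_\pm,Z)$.

The bundle ${}^{sc}TS^{2n}$ is stably trivial by (2) below. Counting the zeros of a section that points towards $Z$ from both sides gives Euler number $\chi(W_+)-\chi(W_-)=0$. A stably trivial bundle of rank $2n$ on $S^{2n}$ with Euler number zero is trivial. So a formal form exists, and Theorem A applies. ∎

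For example, for large $n$ take the boundary of a regular neighbourhood of $S^a\vee S^{a+1}$, where $a=c(n)+1$. The other side has homology in degree $2n-1-a>n$, so it admits no Weinstein structure.

## 5. Proof of Theorem D

**Necessity** (compare [Kl]). Let $x$ be a section of a line bundle $L$ that vanishes transversely exactly on $Z$. Let ${}^bTM$ be the bundle whose sections are the vector fields tangent to $Z$. It is the kernel of the surjection $TM\oplus\mathbb R\to L$ given by $(v,t)\mapsto\nabla_vx-tx$. Hence
$$TM\oplus\mathbb R\cong{}^bTM\oplus L,\qquad {}^bTM\cong{}^{sc}TM\otimes L.\tag{2}$$
If ${}^{sc}TM$ is complex, then so is ${}^bTM$. It follows that $L\cong\det TM$, and that $TM\oplus L\oplus\mathbb R\cong{}^bTM\oplus(L\otimes\mathbb C)$ is complex.

**Sufficiency.** Put $L=\det TM$. The bundle $TM\oplus L\oplus\mathbb R$ is stably complex of rank $2n+2$, so it has an orthogonal complex structure $\mathbb J$. Let $Z\ne\varnothing$ be the zero set of a transverse section of $L$, and write $M=W_\tau$.

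Over $W$ the bundle is $TW\oplus\mathbb R\ell\oplus\mathbb Re$, with $\ell$ and $e$ unit sections. Along $Y$, the involution reverses $\ell$ and the outward normal $\nu$, and fixes $e$. Thus $\mathbb J\ell$ is a unit section of $TW\oplus\mathbb Re$ that is *odd*, meaning reversed by $\tau$ along $Y$.

Odd unit sections are the sections of the sphere bundle of the orientable bundle $(TM\oplus\mathbb R)\otimes L$. Their homotopy classes form a torsor over $H^{2n}(M;\mathbb Z)$. Every homotopy of $\mathbb J\ell$ through such sections lifts to a homotopy of $\mathbb J$.

*Step 1: splittings of $W$.* This step adapts the folded tangent bundle of [CGW]. Let $P\subset\operatorname{int}W$ be a compact domain with outward normal $\nu_1$, and put $C=W\setminus\operatorname{int}P$. Define an odd unit section $u_P$ as follows:

* on $P$ it equals $e$;
* across a collar of $\partial P$ it equals $\cos\vartheta\,e+\sin\vartheta\,\nu_1$, with $\vartheta$ going from $0$ to $\pi$;
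* on $C$, away from the collars, it equals $-e$;
* across a collar of $Y$ it equals $\cos\vartheta\,e+\sin\vartheta\,\nu$, with $\vartheta$ going from $\pi$ to $\pi/2$.

Suppose $\mathbb J\ell=u_P$. Then $E=u_P^\perp\subset TW\oplus\mathbb Re$ is a complex bundle, so $P$ and $C$ are almost complex. On each collar, $E$ is the sum of the tangent bundle of the hypersurface and the line spanned by $w=\partial_\vartheta u_P$.

Across $\partial P$, the vector $w$ turns from $\nu_1$ to $-\nu_1$. So $P$ and $C$ induce homotopic almost contact structures on $\partial P$, viewed as the positive boundary of each. Near $Y$, the vector $w$ turns from $-\nu$ to the invariant vector $-e$. So the structure on the negative boundary $Y$ of $C$ is homotopic to an invariant one.

*Step 2: choosing $P$.* Take a handle decomposition of $W$ without $2n$-handles, ordered by index, and let $P_0$ be the union of the handles of index less than $n$. Over $P_0$, the structure $\mathbb J$ destabilizes uniquely to a complex structure on $TP_0$, with $\ell\mapsto e$ on the complement. Realize it by a Weinstein structure, using (F1).

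Let $Q=D^*S^{n-1}\times D^2$ with its product Weinstein structure. The Legendrian sphere $S^{n-1}\times\{1\}\subset\partial Q$ meets the belt sphere of the $(n-1)$-handle once, transversely. Stabilize it away from that point, obtaining a sphere $\Lambda$ which is loose, or a stabilized knot if $n=2$.

Let $P$ be a boundary connected sum of $P_0$ with copies of $Q$, at least one on each component. Contact $(+1)$-surgery on all the copies of $\Lambda$ gives a contact manifold $(Y',\xi')$. It is overtwisted by (F3), since each component of $P_0$ has connected boundary. The trace of the surgeries is a Weinstein cobordism $K$ from $Y'$ to $\partial P$.

Turned upside down, the handles of $K$ smoothly cancel the added $(n-1)$-handles. So we can identify $P_1=P\cup_{\partial P}K$ with the union of $P_0$ and an outer collar in $W$.

We claim that the numbers of copies of $Q$ can be chosen so that $u_P\simeq\mathbb J\ell$. Take a Morse function $\phi$ on $W$ with $\nabla\phi=\nu$ on $Y$ and with $P_0$ and $P$ as sublevel sets. Between them, let it have one critical point of index $n-1$ for each copy of $Q$. Then $u_P$ is homotopic to the normalization of $\nabla\phi+he$, where $h>0$ inside $P$, $h<0$ inside $C$, and $h=0$ on $Y$. The same description applies to $u_{P_0}$.

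The linear homotopy between these two sections has one nondegenerate zero for each copy of $Q$. So each copy changes the class by a generator of $H^{2n}(M;\mathbb Z)$. If $M$ is non-orientable, this group is $\mathbb Z/2$ and the claim follows. If $M$ is orientable, copies on opposite sides of $Z$ contribute opposite generators, because $\ell$ changes sign and the rank $2n+1$ is odd. The claim follows in this case too.

*Step 3: the cobordism.* Deform $\mathbb J$ so that $\mathbb J\ell=u_P$. The Weinstein structures of $P$ and $K$ have the same positive contact boundary, so together they give a second complex structure on $E|_{P_1}$. It is homotopic to $\mathbb J|_E$ over $P_0$, and hence over $P_1$, which deformation retracts to $P_0$.

Therefore $C_1=W\setminus\operatorname{int}P_1$ is an almost complex cobordism from an invariant structure $\xi_0$ on $Y$ to $\xi'$. By (F2) on $Z$, we take $\xi_0$ to be an invariant overtwisted contact structure. The handles of $C_1$ on $Y$ have indices between $1$ and $n$. So (F1) gives a Weinstein structure on $C_1$ with negative end $\xi_0$ and positive end homotopic to $\xi'$.

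We can make the positive end overtwisted. There are no critical points of index zero, so each component of $Y'$ is reached by a tube of trajectories issuing from a small ball in $Y$. On this tube the Liouville form is $e^t\alpha$. By (F2), replace $\alpha$ inside the ball by an overtwisted form homotopic to it relative to the boundary. The Liouville field does not change, so the structure is still Weinstein. By (F2) again, its ends are isotopic to $\xi_0$ and $\xi'$.

Thus $C=C_1\cup K$ is a Weinstein cobordism from $(Y,\xi_0)$ to $\partial P$. Lemma 3 gives a Liouville domain $P\cup C'$ with an invariant boundary contact form $\alpha_2$, and
$$(P\cup C')_\tau\cong P\cup C_\tau=W_\tau=M.$$
Completing the Liouville domain by $d(\alpha_2/x^2)$, as in §4, gives a scattering symplectic form on this manifold. ∎

In dimension four, the condition says that $TM\oplus\det TM$ is spin$^c$. Since $w_1^2$ always has an integral lift, a closed 4-manifold is scattering symplectic exactly when $w_2(M)$ has one. For example, $\mathbb{RP}^2\times\mathbb{RP}^2$ is not scattering symplectic.

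## 6. Poisson cohomology in every order

Let ${}^b\Omega^\bullet$ be the complex of forms generated near $Z$ by $dx/x$ and the $dy_i$. A symplectic form $\omega$ on $M\setminus Z$ has *order* $m\ge1$ if $x^m\omega$ is a nondegenerate $b$-form near $Z$. Order two means scattering symplectic. In every order, $\pi=\omega^{-1}$ is a smooth Poisson structure on $M$.

Write $\omega=x^{-m}\big(-m\frac{dx}x\wedge a_x+b_x\big)$. Closedness gives $b_0=da_0$, so $\alpha=a_0$ is a contact form on $Y$.

Put $\Omega^\bullet=\Omega^\bullet(Y)$. Following Rumin [Ru], let $\mathcal I^\bullet$ be the ideal generated by $\alpha$ and $d\alpha$, and let $\mathcal J^\bullet$ be its annihilator. A subscript $j$ denotes the $(-1)^j$-eigenspace of $\tau^*$. For two-sided $Z$, these eigenspaces are just the corresponding spaces of forms on $Z$.

**Theorem E.** *For $m\ge1$ and $k\ge1$,*
$$H^k_\pi(M)\cong H^k(M)\oplus H^{k-1}(Z)\oplus\big(\Omega^{k-1}/\mathcal I^{k-1}\big)_{m(k-1)+1}\oplus\bigoplus_{j=m(k-1)+2}^{mk}\Omega^{k-1}_j\ \oplus\ \mathcal J^{k-1}_{mk+1}.$$

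*Proof.* We use Lanius's method of transporting multivector fields by $\omega^\flat$. Up to sign, this intertwines $[\pi,\cdot]$ with $d$ on the dense set $M\setminus Z$.

The map $\omega^\flat$ sends the fields tangent to $Z$ onto $x^{-m}\,{}^b\Omega^1$. Modulo this module, it sends $\partial_x$ to $-mx^{-m-1}\alpha$. So the Poisson complex is isomorphic to the complex $(\mathcal R,d)$ of smooth forms on $M\setminus Z$ which near $Z$ lie in
$$\mathcal R^k=x^{-mk}\,{}^b\Omega^k+x^{-mk-1}\alpha\wedge{}^b\Omega^{k-1}.$$

Taylor expansion splits the quotient $\mathcal R/{}^b\Omega$ into subcomplexes $\mathcal R_j$, for $j\ge1$. The space $\mathcal R_j^k$ consists of the forms
$$x^{-j}\Big(A+\frac{dx}x\wedge B\Big),\qquad A\in\Omega^k_j,\quad B\in\Omega_j^{k-1}.$$
Here $A$ and $B$ are arbitrary if $j\le mk$, divisible by $\alpha$ if $j=mk+1$, and zero if $j>mk+1$. We have
$$d(x^{-j}\theta)=x^{-j}\Big(d\theta-j\frac{dx}x\wedge\theta\Big),\qquad d\Big(x^{-j}\Big(A+\frac{dx}x\wedge B\Big)\Big)=d\Big(x^{-j}\Big(A+\frac{dB}j\Big)\Big).$$

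So every cocycle in $\mathcal R_j^k$ equals $d(x^{-j}\theta)$ for a unique $\theta\in\Omega_j^{k-1}$. If $j\le mk$, every $\theta$ occurs. If $j=mk+1$, the condition is $\alpha\wedge\theta=\alpha\wedge d\theta=0$, which means $\theta\in\mathcal J^{k-1}$.

The coboundaries correspond to $\theta=A+dB/j$, with $(A,B)$ allowed in degree $k-1$. These are all forms if $j\le m(k-1)$, exactly $\mathcal I_j^{k-1}$ if $j=m(k-1)+1$, and zero for larger $j$. This gives the last three terms of the formula.

Each cocycle $d(x^{-j}\theta)$ lifts to the global cocycle $d(\chi x^{-j}\theta)\in\mathcal R^k$, where $\chi(x)$ is an even cutoff equal to $1$ near $0$. So the connecting maps in the long exact sequence of ${}^b\Omega\subset\mathcal R$ vanish. The Mazzeo–Melrose isomorphism $H^k({}^b\Omega)\cong H^k(M)\oplus H^{k-1}(Z)$ [Me] finishes the proof. ∎

For $m=2$, the formula in [Lan] has $\Omega^{k-1}/(\alpha\wedge\Omega^{k-2})$ in place of $\Omega^{k-1}/\mathcal I^{k-1}$. The two agree for $k\le2$. In higher degrees, some of the cocycles listed there are exact. For instance, $d(x^{-5}d\alpha)$ is the differential of $5x^{-6}dx\wedge\alpha\in\mathcal R^2$.
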